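\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\e}{\varepsilon}
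\newcommand{\Bad}{\mathbf{Bad}(\mathbf r,\mathbf s)}

\begin{document}

\title{Bounded Orbits and Badly Approximable Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the points of a finite volume homogeneous space with bounded orbit under an Ad-diagonalizable flow form a hyperplane absolute winning set, and that so do the weighted badly approximable matrices of any size. This settles a conjecture of An, Guan and Kleinbock and a conjecture of Kleinbock. For irreducible lattices in semisimple groups, the flow may be replaced by any lacunary sequence of group elements.
\end{abstract}

\maketitle

\section{Main Results.}

Let $G$ be a Lie group and $\Gamma$ a lattice in $G$. A subset of $G/\Gamma$ is \emph{bounded} if its closure is compact. For $T\subset G$ put
\[
E(T):=\{y\in G/\Gamma : Ty \text{ is bounded}\}.
\]
If $G/\Gamma$ is not compact and $T$ is an ergodic flow, then $E(T)$ is a null set. We show that it is nevertheless \emph{hyperplane absolute winning}, or \emph{HAW}. The definition is recalled in Section \ref{Winning}. HAW sets are winning for Schmidt's game and have full Hausdorff dimension in every nonempty open set. Their class is closed under countable intersections and $C^1$-diffeomorphisms.

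\begin{theorem}\label{MT1}
Let $\Gamma$ be a lattice in a Lie group $G$, and let $F=\{g_t:t\in\R\}$ be a one-parameter subgroup such that $\Ad F$ is diagonalizable over $\mathbb C$.
\begin{enumerate}
\item The set $E(F)$ is HAW in $G/\Gamma$.
\item Assume that $\Ad F$ is diagonalizable over $\R$. Let $F^+=\{g_t:t\geq0\}$ and let $H$ be the expanding horospherical subgroup of $g_1$. Then $\{h\in H: hy\in E(F^+)\}$ is HAW in $H$ for every $y\in G/\Gamma$.
\end{enumerate}
\end{theorem}

In particular, for countably many such flows, the points all of whose orbits are bounded form a set of full dimension.

The group law of $F$ plays almost no role in the proof. Call a countable family $(g_\nu)$ in $G$ \emph{lacunary} if
\begin{equation}\label{Lacunary}
\sup_{L\geq1}\ \bigl|\{\nu : L\leq \|\Ad g_\nu\|<2L\}\bigr|<\infty .
\end{equation}
The $g_\nu$ need not commute or be diagonalizable.

\begin{theorem}\label{MT2}
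Let $G$ be a connected semisimple Lie group with finite centre and without compact factors, and let $\Gamma$ be an irreducible lattice. For every lacunary family $(g_\nu)$ in $G$, the set $E(\{g_\nu\})$ is HAW in $G/\Gamma$.
\end{theorem}

Now let $\mathbf r=(r_1,\dots,r_m)$ and $\mathbf s=(s_1,\dots,s_n)$ be \emph{weights}, that is, positive numbers with $\sum r_i=\sum s_j=1$. A real $m\times n$ matrix $A$ belongs to the set $\Bad$ of \emph{badly approximable} matrices if
\[
\inf_{\mathbf p\in\Z^m,\ \mathbf q\in\Z^n\setminus\{0\}}\ \max_i |(A\mathbf q-\mathbf p)_i|^{1/r_i}\cdot\max_j|q_j|^{1/s_j}>0 .
\]

\begin{theorem}\label{MT3}
For all $m,n\geq1$ and all weights, $\Bad$ is HAW in $\R^{m\times n}$. More generally, let $\Omega\subset\R^p$ be open and connected, and let $f:\Omega\to\R^{m\times n}$ be an analytic map on whose image no nonzero polynomial of degree at most $2(m+n)^2$ vanishes identically. Then $f^{-1}(\Bad)$ is HAW in $\Omega$.
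\end{theorem}

Thus any countable intersection of sets $\Bad$ has dimension $mn$. This is the matrix form of Schmidt's conjecture.

\begin{remark}[Earlier work]
Dani \cite{Dani} in rank one, and Kleinbock and Margulis \cite{KM96} in general, proved that $E(F)$ has full dimension. Kleinbock and Weiss \cite{KW13} showed that it is winning for a modified Schmidt game. That game depends on $F$, so it does not allow one to intersect over arbitrary flows. An, Guan and Kleinbock \cite{AGK} conjectured Theorem \ref{MT1}(1) and proved it for $\SL_3(\R)/\SL_3(\Z)$. Further known cases include certain flows on $\SL_n(\R)/\SL_n(\Z)$ \cite{GW} and quotients of products of $\SL_2(\R)$ \cite{AGGL}.

The conjecture that $\Bad$ is winning is due to Kleinbock \cite{K98}. Schmidt's conjecture was proved for vectors in the plane by Badziahin, Pollington and Velani \cite{BPV}, and for vectors in higher dimensions by Beresnevich \cite{Ber}. An \cite{An} established the winning property in the plane. The HAW property was proved for matrices with equal weights by Broderick, Fishman and Simmons \cite{BFS}, and for vectors with arbitrary weights by Beresnevich, Nesharim and Yang \cite{BNY}. To our knowledge both conjectures were open in general. A counterpart of Theorem \ref{MT2} for nondense orbits on tori is in \cite{BFK}.
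\end{remark}

\begin{remark}[The method]
Schroeder and Weil \cite[Section 5]{SW} construct aperiodic geodesics by coding nested cubes by words and counting the good words. Each bad extension is charged to a shorter good word, and an induction shows that the number of good words grows by a fixed factor at each step. We use this argument in Section \ref{Counting}. The same kind of recursion underlies the generalized Cantor sets of Badziahin and Velani \cite{BV}, and it is combined with quantitative nondivergence in \cite{Ber,BNY}.

What has to be found is a notion of good word for which the induction closes. We require that \emph{every} proper rational subspace of the Lie algebra has large covolume somewhere on the ball coded by the word. If a subspace fails this test, then its stabilizer produces a short vector in an auxiliary lattice. The same test, passed by a shorter word, is exactly the hypothesis under which such short vectors are rare.
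\end{remark}

\emph{Organization of the paper.} Section \ref{Winning} reduces the HAW property to a statement on trees of balls. In Section \ref{Spaces} we state a general existence theorem and deduce Theorems \ref{MT1} and \ref{MT2} from it. Section \ref{Matrices} does the same for Theorem \ref{MT3}. The existence theorem is proved in Section \ref{Proofs}.

\section{Winning Sets.}\label{Winning}

All balls are closed Euclidean balls of positive radius, and $\|f\|_B$ is the supremum of $\|f\|$ on $B$. We write $a\ll b$ if $a\leq Cb$ for a constant $C$ which depends only on the data fixed at that point, and $a\asymp b$ if $a\ll b\ll a$.

The \emph{hyperplane absolute game} on $\R^p$ has a parameter $0<\beta<1/3$. Bob starts with a ball $B_0$. After he has played a ball $B_i$ of radius $r_i$, Alice deletes the closed $\delta$-neighborhood of an affine hyperplane, for some $0<\delta\leq\beta r_i$. Bob then plays a ball $B_{i+1}$ of radius at least $\beta r_i$ in what is left of $B_i$.

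\begin{definition}
A set $S\subset\R^p$ is \emph{HAW} if, for every $\beta$, Alice has a strategy which ensures that $\bigcap_i B_i$ meets $S$. A subset $S$ of an open set $\Omega$ is \emph{HAW in $\Omega$} if $S\cup(\R^p\setminus\Omega)$ is HAW. A subset of a manifold is \emph{HAW} if it is so in each chart of an atlas.
\end{definition}

For the independence of the atlas and the properties quoted above, see \cite{BFKRW,KW15}.

Let $\mathcal A=\{0,\dots,p\}$ be an alphabet of $k:=p+1$ letters. The number of letters of a finite word $w$ is $|w|$, and $\emptyset$ is the empty word. Let $\Sigma=\mathcal A^{\N}$, let $[w]\subset\Sigma$ be the cylinder of sequences beginning with $w$, and let $\mu$ be the measure with $\mu[w]=k^{-|w|}$.

\begin{definition}
A \emph{tree} is a family of balls $B_w\subset\R^p$, indexed by the finite words, for which there are $\rho>0$ and $\beta,\theta\in(0,1)$ such that for every $w$:
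\begin{itemize}
\item[(T1)] the radius of $B_w$ lies in $[\beta\rho\theta^{|w|},\rho\theta^{|w|}]$, and $B_{wa}\subset B_w$ for all $a\in\mathcal A$;
\item[(T2)] for every affine hyperplane $P$ there is $a\in\mathcal A$ with $\dist(B_{wa},P)>\rho\theta^{|w|+1}$.
\end{itemize}
The ball $B_\emptyset$ is the \emph{root}. The balls along $\omega\in\Sigma$ shrink to a point $\pi(\omega)$, and $\pi(\Sigma)$ is the \emph{limit set}.
\end{definition}

We regard functions on the root as functions on $\Sigma$ by means of the continuous map $\pi$. For a fixed word $u$, the balls $B_{uw}$ again form a tree, which we call a \emph{subtree}.

The following criterion is a variant of those in \cite{BHNS,BNY}, from which we take the idea of building a fractal out of Bob's strategy.

\begin{proposition}\label{Criterion}
Let $\Omega\subset\R^p$ be open and let $S\subset\Omega$ be $\sigma$-compact. If $S$ meets the limit set of every tree with root in $\Omega$, then $S$ is HAW in $\Omega$.
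\end{proposition}

\begin{proof}
Write $S\cup(\R^p\setminus\Omega)$ as a countable union of compact sets $S_j$. Alice wins a play if and only if some $S_j$ meets every $B_i$. This is an $F_\sigma$ condition on the play, where the set of moves is given the discrete topology. Borel games on arbitrary sets of moves are determined \cite[Theorem 20.5]{Kechris}. So if $S$ is not HAW in $\Omega$, then Bob has a winning strategy for some $\beta$. Let $B_\emptyset$ be his first ball and $\rho$ its radius. Let $\theta<\beta$ be small, and put $\rho_m=\rho\theta^m$.

We attach to each word $w$ a finite play which follows this strategy and ends with a ball $B_w$. Assume that this is done for $w$, with $|w|=m$ and with radius in $[\beta\rho_m,\rho_m]$. For $a=0,\dots,p$ in turn, continue the play of $w$ as follows, Alice always deleting the widest neighborhood allowed. She first chooses a hyperplane containing the centres of $B_{w0},\dots,B_{w(a-1)}$. After that she chooses hyperplanes through the centre of the current ball, which at least halves the radius each time. Let $B_{wa}$ be Bob's first ball of radius at most $\rho_{m+1}$. Its radius is at least $\beta\rho_{m+1}$, so (T1) holds.

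The centre of $B_{wa}$ has distance at least $\beta^2\rho_m$ from the affine span of the preceding centres. Hence the $p+1$ centres span a simplex of volume at least $(\beta^2\rho_m)^p/p!$. If (T2) failed, this simplex would lie in $B_w$ and within $2\theta\rho_m$ of a hyperplane, and its volume would be at most $4\theta\rho_m(2\rho_m)^{p-1}$. This is impossible for small $\theta$.

We have obtained a tree. Each point of its limit set is the outcome of a play won by Bob, and so lies in $\Omega\setminus S$. Some subtree therefore has its root in $\Omega$ and a limit set disjoint from $S$, contrary to the assumption.
\end{proof}

We next record how analytic functions behave on a tree. Part (2) is a version of \cite[Section 7]{KLW}.

\begin{lemma}\label{Analytic}
Fix a tree and a finite-dimensional space $\mathcal F$ of maps from $B_\emptyset$ to a Euclidean space, each analytic in a neighborhood of $B_\emptyset$. There is $\alpha>0$ such that for all nonzero $f\in\mathcal F$, all words $w$ and all $\e>0$:
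\begin{enumerate}
\item $\theta^{|w|}\|\partial_if\|_{B_w}\ll\|f\|_{B_w}$ for $1\leq i\leq p$;
\item $\mu\{\omega\in[w]:\|f(\omega)\|\leq\e\|f\|_{B_w}\}\ll\e^\alpha\mu[w]$;
\item $\|f\|_{B_w}\ll\max_{\omega\in[w]}\|f(\omega)\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to coordinates, we may assume that the maps are real-valued. At each point some derivative of a nonzero $f$ is nonzero. By compactness of $B_\emptyset$ and of the unit sphere of $\mathcal F$, there is $J\geq1$ with $\max_{|\gamma|\leq J}|\partial^\gamma f(x)|\gg\|f\|_{B_\emptyset}$ for all $f$ and $x$. Let $B\subset B_\emptyset$ be a ball with radius $r$ and centre $x_0$, and put
\[
M_r(x):=\max_{|\gamma|\leq J}r^{|\gamma|}|\partial^\gamma f(x)|\gg r^J\|f\|_{B_\emptyset}.
\]
Taylor's formula at $x$, with remainder $O(r^{J+1}\|f\|_{B_\emptyset})=O(rM_r(x))$, gives
\begin{equation}\label{Taylor}
r^{|\gamma|}\|\partial^\gamma f\|_B\ll M_r(x)\qquad\text{for all }x\in B,\ |\gamma|\leq J+1 .
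\end{equation}
The Taylor polynomial of degree $J$ at $x_0$ has supremum $\gg M_r(x_0)$ on $B$, and differs from $f$ there by $O(rM_r(x_0))$. Hence $M_r(x_0)\ll\|f\|_B$ if $r$ is at most a small constant $r_0$. For larger $r$ the same follows by using the concentric ball of radius $r_0$. Together with \eqref{Taylor} this proves (1).

By (T2), for every word $z$, hyperplane $P$ and $j\geq0$,
\begin{equation}\label{Decay}
\mu\{\omega\in[z]:\dist(\pi(\omega),P)\leq\rho\theta^{|z|+j}\}\leq(1-1/k)^j\mu[z].
\end{equation}
For (2), rescale so that $B_w$ has radius $1$ and $\|f\|_{B_w}=1$. Then the derivatives of order at most $J+1$ are $O(1)$ on $B_w$, and at every point some derivative of order at most $J$ is $\gg1$ in absolute value. We may assume that $\e$ is small. Put $\e_j=\e^{4^{-j}}$. If $|f(x)|\leq\e$, consider the least $j$ such that a derivative of order $j+1$ exceeds $\e_{j+1}$ in absolute value at $x$. Then $j<J$, and there is $F=\partial^\gamma f$ with $|\gamma|=j$ and
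\begin{equation}\label{Gradient}
|F(x)|\leq\e_j,\qquad\|\nabla F(x)\|>\e_j^{1/4}.
\end{equation}
Fix $\gamma$, and divide $[w]$ into cylinders $[z]$ whose balls have radius $\asymp\e_j^{1/2}$. If $x,x'\in B_z$ both satisfy \eqref{Gradient}, then $|\langle\nabla F(x),x'-x\rangle|\ll\e_j$. So the points of $B_z$ satisfying \eqref{Gradient} lie within $O(\e_j^{3/4})$ of one hyperplane. By \eqref{Decay}, their proportion in $[z]$ is at most a constant times a fixed positive power of $\e_j$. Summing over $z$ and $\gamma$ gives (2). Finally, (3) is (2) with a small constant $\e$.
\end{proof}

\section{Homogeneous Spaces.}\label{Spaces}

Until the proof of Theorem \ref{MT2}, let $G$ be a connected semisimple Lie group with trivial centre and without compact factors. Let $\g$ be its Lie algebra and $d=\dim\g\geq3$. We identify $G$ with $\Ad G\subset\SL(\g)$. It acts on the exterior powers $\bigwedge^j\g$, and we write $X\cdot v$ for the derived action of $X\in\g$. The operator norm of $g$ on $\g$ is $\|g\|\geq1$.

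We consider two kinds of noncocompact lattices $\Gamma$. To each we attach a Euclidean norm on $\g$ and a set $\V$ of \emph{test vectors}.

\smallskip
\noindent\textbf{Case (A).} There is a lattice $\g_\Z\subset\g$, closed under the bracket, such that $\g_\Z\otimes\Q$ is a simple Lie algebra over $\Q$ and $\Gamma$ is commensurable with the stabilizer $G_\Z$ of $\g_\Z$.

We identify $(\g,\g_\Z)$ with $(\R^d,\Z^d)$, and let $\V$ consist of all nonzero $X_1\wedge\dots\wedge X_j$ with $X_i\in\g_\Z$ and $1\leq j<d$. Since $\g$ has no proper nonzero rational ideal,
\begin{equation}\label{NotFixed}
\g\cdot v\neq0\qquad\text{for all }v\in\V .
\end{equation}

\noindent\textbf{Case (R).} The group $G$ has real rank one.

We use the norm given by the Killing form and a Cartan involution. Let $K$ be the corresponding maximal compact subgroup, and $o\in G/K$ the base point. The root space decomposition is an orthogonal grading $\g=\bigoplus_{|j|\leq q}\g_j$ with $q\in\{1,2\}$. Let $a_t\in G$ act on $\g_j$ by $e^{jt}$. For $0\neq v\in G\g_q$, the Iwasawa decomposition shows that $g^{-1}o\mapsto\log\|gv\|$ is a positive multiple of a Busemann function. So $\{g^{-1}o:\|gv\|<1\}$ is an open horoball, and every open horoball arises in this way. By \cite{GR} there is a $\Gamma$-invariant family of disjoint open horoballs such that $\Gamma$ acts cocompactly on the complement of their union. Let $\V$ contain one vector for each of them. Then
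\begin{equation}\label{Disjoint}
\text{for each }g\in G,\text{ at most one }v\in\V\text{ has }\|gv\|<1 .
\end{equation}

Every irreducible noncocompact lattice falls under (A) or (R). This is Margulis' arithmeticity theorem, in the form it takes for noncocompact lattices; see \cite[Chapter 5]{Morris}. In both cases, for $T\subset G$,
\begin{equation}\label{Mahler}
\inf\{\|gv\|:g\in T,\ v\in\V\}>0\quad\Longrightarrow\quad T\Gamma\text{ is bounded in }G/\Gamma .
\end{equation}
In case (A) this follows from Mahler's criterion and the properness of the map $G/G_\Z\to\SL_d(\R)/\SL_d(\Z)$, see \cite[Chapters I and X]{Rag}. In case (R) the hypothesis says that the points $g^{-1}o$ enter the horoballs only to a bounded depth.

Let $\Omega\subset\R^p$ be open and let $\varphi:\Omega\to G$ be analytic. Define $Z_i:\Omega\to\g$ by $\partial_i\varphi=\ad(Z_i)\varphi$. Then
\begin{equation}\label{Derivative}
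\partial_i(g\varphi v)=(gZ_i)\cdot(g\varphi v)\qquad\text{for }g\in G,\ v\in\V .
\end{equation}

\begin{definition}
A set $T\subset G$ \emph{expands} $\varphi$ on a ball $B\subset\Omega$ if there are $c_0,\kappa>0$ such that for all $g\in T$:
\begin{itemize}
\item[(E1)] $\max_i\|gZ_i(x)\|\geq c_0\|g\|$ for all $x\in B$;
\item[(E2)] $\|g\varphi v\|_B\geq c_0\|g\|^\kappa$ for all $v\in\V$.
\end{itemize}
\end{definition}

All our results come from the following theorem, whose proof occupies Section \ref{Proofs}.

\begin{theorem}\label{Existence}
Assume case (A) or (R). Let a tree with root in $\Omega$ be given, and let $(g_\nu)$ be a lacunary family which expands $\varphi$ on the root. Then the limit set contains a point $x$ such that $\{g_\nu\varphi(x)\Gamma\}$ is bounded.
\end{theorem}

For submersions the expansion hypothesis is automatic.

\begin{lemma}\label{Submersion}
If $\varphi$ is a submersion, then $G$ expands $\varphi$ on every ball $B\subset\Omega$.
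\end{lemma}

\begin{proof}
The $Z_i(x)$ span $\g$ for each $x$, so (E1) follows by compactness.

Let $U$ be an irreducible real $G$-module. For $0\neq u\in U$ the set $\varphi(B)u$ spans $U$, because $\varphi(B)$ has interior points. By compactness,
\begin{equation}\label{Irreducible}
\|M\varphi u\|_B\gg\|M\|\,\|u\|\qquad\text{for all }M\in\operatorname{End}(U),\ u\in U .
\end{equation}
In case (R) take $U=\g$. This gives (E2), since $\inf_{v\in\V}\|v\|>0$ by \eqref{Disjoint}.

In case (A), choose a simple ideal $\g'$ of $\g$ with $\|g|_{\g'}\|\gg\|g\|$. Let $v\in\V$ lie in $V=\bigwedge^j\g$, and fix a decomposition of $V$ into irreducible modules $U$. The subspace $V_0$ annihilated by $\g'$ is the sum of some of them. On every $U$ we have $\det g|_U=1$, and so $\|g|_U\|\geq1$. If $U\not\subset V_0$, then $\g'$ embeds equivariantly in $\operatorname{End}(U)$, and so
\[
\|g\|\ll\|g|_U\|\,\|g^{-1}|_U\|\ll\|g|_U\|^{\dim U}.
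\]
Applying \eqref{Irreducible} to the components of $v$, we get
\begin{equation}\label{TwoBounds}
\|g\varphi v\|_B\gg\max\bigl\{\|v\|,\ \|g\|^{1/\dim V}\dist(v,V_0)\bigr\}.
\end{equation}
The annihilator of $v$ in $\g$ is a rational subspace, and it is proper by \eqref{NotFixed}. The largest ideal contained in it is rational too, hence zero. Therefore $v\notin V_0$. The ideal $\g'$, and with it $V_0$, is defined by linear equations with algebraic coefficients. As $v$ is integral, Liouville's inequality gives $\dist(v,V_0)\gg\|v\|^{-b}$ for a constant $b\geq0$. The maximum in \eqref{TwoBounds} is thus $\gg\|g\|^{1/((b+1)\dim V)}$. There are only finitely many choices of $\g'$ and $j$, so (E2) follows.
\end{proof}

Note that $E(T)$ is always $\sigma$-compact. Indeed, it is the union of the sets $\bigcap_{g\in T}g^{-1}C$, where $C$ runs through a compact exhaustion of $G/\Gamma$.

\begin{proof}[Proof of Theorem \ref{MT2}]
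Dividing by the finite centre does not affect boundedness, and there is nothing to prove if $\Gamma$ is cocompact. So we are in case (A) or (R). The space $G/\Gamma$ has an atlas of parametrizations $x\mapsto\varphi(x)\Gamma$ with $\varphi$ an analytic local diffeomorphism. In each of them, Lemma \ref{Submersion} and Theorem \ref{Existence} verify the hypothesis of Proposition \ref{Criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Each component of $G/\Gamma$ is the quotient of the identity component of $G$ by a lattice. So we may assume that $G$ is connected.

We use two structure theorems. First, let $\bar G$ be the largest quotient of $G$ which is semisimple with trivial centre and without compact factors. Then the image $\bar\Gamma$ of $\Gamma$ is a lattice, and the map $G/\Gamma\to\bar G/\bar\Gamma$ is proper; see \cite[Section 6]{BQ}. Second, $\bar G$ is a product of normal subgroups $G_i$ containing irreducible lattices $\Gamma_i$ whose product has finite index in $\bar\Gamma$ \cite[Theorem 5.22]{Rag}. Let $\pr_i:G\to G_i$ be the projections. Then $T\Gamma$ is bounded if and only if every $\pr_i(T)\Gamma_i$ is bounded.

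Finite intersections of HAW sets are HAW, so it suffices to treat boundedness in a single noncompact $G_i/\Gamma_i$. It also suffices to consider integer times $\nu$. Put $\bar g_\nu=\pr_i(g_\nu)$. The element $\bar g_1$ is diagonalizable over $\mathbb C$ and has determinant $1$. If all its eigenvalues have modulus $1$, then $(\bar g_\nu)$ is bounded and so is every orbit. Otherwise there are $\lambda_\pm>0$ with $\|\bar g_{\pm\nu}\|\asymp e^{\lambda_\pm\nu}$ for $\nu\geq0$, and $(\bar g_\nu)_{\nu\in\Z}$ is lacunary. We assume the latter.

(1) Let $x\mapsto\psi(x)\Gamma$ be a parametrization with $\psi$ an analytic local diffeomorphism into $G$. Then $\varphi=\pr_i\circ\psi$ is a submersion. Apply Lemma \ref{Submersion}, Theorem \ref{Existence} and Proposition \ref{Criterion}.

(2) Write the Lie algebra of $G_i$ as $\mathfrak p\oplus\mathfrak h$, where $\bar g_1$ has eigenvalues at most $1$ on $\mathfrak p$ and greater than $1$ on $\mathfrak h$. The Lie algebra of $H$ maps onto $\mathfrak h$. Let $y=h_0\Gamma$, let $\psi:\Omega\to H$ be an analytic parametrization, and put $\varphi(x)=\pr_i(\psi(x)h_0)$. It is enough to show that $(\bar g_\nu)_{\nu\geq0}$ expands $\varphi$ on every ball $B\subset\Omega$.

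The vectors $Z_1(x),\dots,Z_p(x)$ span $\mathfrak h$, which contains the top eigenspace of $\bar g_1$. This gives (E1). The map $(X,x)\mapsto\exp(X)\varphi(x)$ is a submersion near some small ball in $\mathfrak p\times B$, where it satisfies (E2) by Lemma \ref{Submersion}. The elements $\bar g_\nu\exp(X)\bar g_\nu^{-1}$ remain bounded for $\nu\geq0$ and bounded $X\in\mathfrak p$. Hence $\|\bar g_\nu\exp(X)\varphi(x)v\|\ll\|\bar g_\nu\varphi(x)v\|$, and $\varphi$ satisfies (E2) on $B$.
\end{proof}

\begin{remark}
The bound in \eqref{Lacunary} cannot be relaxed to $O(\log 2L)$. A lattice in the group of positive diagonal matrices of $\SL_3(\R)$ satisfies this weaker bound. By Einsiedler, Katok and Lindenstrauss \cite{EKL}, its bounded orbits in the eight-dimensional space $\SL_3(\R)/\SL_3(\Z)$ fill a set of dimension only $2$.
\end{remark}

\section{Matrices.}\label{Matrices}

Let $\g=\mathfrak{sl}_{m+n}(\R)$ and $\g_\Z=\mathfrak{sl}_{m+n}(\Z)$. Let $G$ and $\Gamma$ be the images of $\SL_{m+n}(\R)$ and $\SL_{m+n}(\Z)$ under $\Ad$. We are in case (A). Put
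\[
X=\diag(r_1,\dots,r_m,-s_1,\dots,-s_n),\qquad g_t=\Ad\exp(tX),\qquad u_A=\Ad\begin{pmatrix}I_m&A\\0&I_n\end{pmatrix}.
\]
By the weighted form of Dani's correspondence \cite{K98}, a matrix $A$ lies in $\Bad$ if and only if $\{g_tu_A\Gamma:t\geq0\}$ is bounded.

Expansion properties like the next one are well known; compare \cite{KW08,Shi}.

\begin{lemma}\label{MatrixExpansion}
Let $f$ be as in Theorem \ref{MT3} and let $\varphi(x)=u_{f(x)}$. Then $\{g_t:t\geq0\}$ satisfies (E2) on every ball $B\subset\Omega$.
\end{lemma}

\begin{proof}
Let $V=\bigwedge^j\g$ with $1\leq j<d$. Then $V=V^G\oplus V'$, where $V^G$ is the space of fixed vectors and $V'$ is the span of $\g\cdot V$. Both summands are rational. By \eqref{NotFixed}, the components $v'\in V'$ of the test vectors in $V$ are nonzero. They have bounded denominators, so $\|v'\|\gg1$. Let $P$ be the projection of $V'$ onto the sum of the eigenspaces of $X$ with positive eigenvalue, along the other eigenspaces.

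We claim that $P$ is the identity on the space of vectors in $V'$ fixed by all $u_A$. This space is invariant under the diagonal matrices, so it is spanned by weight vectors. Let $e$ be one of them, with weight $\chi$. For $1\leq a\leq m$ and $1\leq b\leq n$, consider the copy of $\mathfrak{sl}_2$ spanned by the elementary matrices $E_{a,m+b}$, $E_{m+b,a}$ and by $H_{ab}=E_{aa}-E_{m+b,m+b}$. The vector $e$ is a highest weight vector for it. Hence $\chi(H_{ab})\geq0$, with equality only if this copy annihilates $e$. The copies generate $\g$, and $e\notin V^G$, so some inequality is strict. Since $X=\sum_{a,b}r_as_bH_{ab}$, we get $\chi(X)>0$, as claimed.

For $0\neq v'\in V'$, the span of the vectors $u_Av'$ is invariant under the unipotent group $\{u_A\}$, and so contains a nonzero vector fixed by this group. By the claim, the polynomial map $A\mapsto Pu_Av'$ is not zero. Its degree is at most $2j\leq2(m+n)^2$, so it does not vanish identically on $f(\Omega)$. By analyticity it does not vanish identically on $f(B)$ either. Thus $v'\mapsto\|P\varphi v'\|_B$ is a norm on $V'$. If $\lambda$ is the least positive eigenvalue of $X$ on $V'$, then
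\[
\|g_t\varphi v\|_B\gg\|g_tP\varphi v'\|_B\gg e^{\lambda t}\|v'\|\gg e^{\lambda t}.
\]
Since $\|g_t\|\ll e^{2t}$, this is (E2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
The first assertion is the case where $f$ is the identity. Let $r_a$ and $s_b$ be the largest entries of $\mathbf r$ and $\mathbf s$. Then $\|g_t\|\asymp e^{(r_a+s_b)t}$ for $t\geq0$, so $(g_\nu)_{\nu\in\N}$ is lacunary.

Let a tree with root in $\Omega$ be given. The entry $f_{ab}$ is not constant. By Lemma \ref{Analytic}(3), some $\partial_if_{ab}$ is nonzero at a point of the limit set. After passing to a subtree, we may assume that $\partial_if_{ab}$ has no zero on the root. For $\varphi=u_f$ we have $Z_i=\left(\begin{smallmatrix}0&\partial_if\\0&0\end{smallmatrix}\right)$, and so $\|g_tZ_i\|\gg e^{(r_a+s_b)t}$ on the root. This is (E1), and (E2) is Lemma \ref{MatrixExpansion}. By Theorem \ref{Existence} the limit set meets the $\sigma$-compact set $f^{-1}(\Bad)$. Now apply Proposition \ref{Criterion}.
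\end{proof}

\begin{remark}
The condition on $f$ admits curves, but it is stronger than the nondegeneracy assumed for vectors in \cite{Ber}. We have not tried to find the weakest condition.
\end{remark}

\section{Proofs.}\label{Proofs}

Fix the data of Theorem \ref{Existence}. Implied constants may depend on these data, but not on the index $\nu$, on words, on test vectors or on the parameter $R$ below. For $g\in G$ define the \emph{height} of a word $w$ by
\[
\hgt_g(w):=\inf_{v\in\V}\|g\varphi v\|_{B_w}.
\]
The coordinates of the maps $g\varphi v$ lie in one finite-dimensional space of analytic functions, so Lemma \ref{Analytic} applies to these maps with uniform constants. Put
\[
D:=d^2+d+1 .
\]
The main estimate says that a word of large height has few extensions of small height, as long as $g$ still stretches their balls.

\begin{proposition}\label{Key}
There are $C,\alpha>0$ with the following property. Let $g$ be one of the $g_\nu$, let $R\geq1$, let $u$ be a word and let $m\geq|u|$. Assume that
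\begin{equation}\label{KeyHyp}
\hgt_g(u)\geq R^D\qquad\text{and}\qquad\theta^m\|g\|\geq R^D .
\end{equation}
Then at most $CR^{-\alpha}k^{m-|u|}$ words $w$ of length $m$ begin with $u$ and satisfy $\hgt_g(w)<R$.
\end{proposition}

We first deduce the theorem, and then prove the proposition in each of the two cases.

\subsection{Proof of Theorem \ref{Existence}.}\label{Counting}

Let $m_\nu\geq0$ be the integer with
\begin{equation}\label{Level}
1\leq\theta^{m_\nu}\|g_\nu\|<\theta^{-1}.
\end{equation}
By \eqref{Lacunary} there is $N$ such that each integer equals $m_\nu$ for at most $N$ indices $\nu$. With $\kappa$ from (E2), put
\[
\tau:=\frac{\min\{1,\kappa/2\}}{D},\qquad R_l:=\theta^{-\tau l},\qquad c:=k\,\theta^{\tau\alpha/(2D)}\in(0,k).
\]
Then $R_l^D=R_{Dl}\leq\theta^{-l}$ and $(k/c)^{Dl}=R_l^{\alpha/2}$. Choose $l_0\geq1$ so large that $c_0\theta^{-\kappa l_0/2}\geq1$ and
\begin{equation}\label{Condition}
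k-kCN\sum_{l\geq l_0}R_l^{-\alpha/2}\geq c .
\end{equation}
By (E2) and \eqref{Level},
\begin{equation}\label{Start}
\hgt_{g_\nu}(\emptyset)\geq c_0\theta^{-\kappa m_\nu}\geq R_{m_\nu}^D\qquad\text{whenever }m_\nu\geq l_0 .
\end{equation}

\begin{definition}
A word $w$ is \emph{admissible} if
\[
\hgt_{g_\nu}(w)\geq R_{m_\nu-|w|}\qquad\text{for all }\nu\text{ with }m_\nu-|w|\geq l_0 .
\]
It is \emph{good} if all its prefixes, including $w$ itself, are admissible. The set of good words of length $m$ is denoted by $\W(m)$.
\end{definition}

The empty word is good by \eqref{Start}.

\begin{lemma}\label{Recursion}
Let $m\geq1$ and put $j_l=\min\{m,(D-1)l\}$. Then
\[
|\W(m)|\geq k\,|\W(m-1)|-CN\sum_{l\geq l_0}R_l^{-\alpha}\,k^{j_l}\,|\W(m-j_l)| .
\]
\end{lemma}

\begin{proof}
There are $k|\W(m-1)|$ words of length $m$ whose proper prefixes are all good. If such a word $w$ is not good, then $\hgt_{g_\nu}(w)<R_l$ for some $\nu$ with $l:=m_\nu-m\geq l_0$. Each value of $l$ comes from at most $N$ indices.

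Fix $\nu$, and charge $w$ to its prefix $u\in\W(m-j_l)$. If $j_l=(D-1)l$, then $m_\nu-|u|=Dl$, and admissibility of $u$ gives $\hgt_{g_\nu}(u)\geq R_{Dl}=R_l^D$. Otherwise $u$ is empty, and the same bound follows from \eqref{Start}. Moreover $\theta^m\|g_\nu\|\geq\theta^{-l}\geq R_l^D$. By Proposition \ref{Key}, at most $CR_l^{-\alpha}k^{j_l}$ words are charged to each $u$. Sum over $u$ and $\nu$.
\end{proof}

\begin{lemma}\label{Growth}
For all $m\geq1$ we have $|\W(m)|\geq c\,|\W(m-1)|$.
\end{lemma}

\begin{proof}
Assume this for all smaller values of $m$. Since $1\leq j_l\leq Dl$ and $c<k$,
\[
k^{j_l}|\W(m-j_l)|\leq k^{j_l}c^{1-j_l}|\W(m-1)|\leq kR_l^{\alpha/2}|\W(m-1)| .
\]
Insert this in Lemma \ref{Recursion} and use \eqref{Condition}.
\end{proof}

So there are good words of every length. By compactness there is $\omega\in\Sigma$ all of whose prefixes are good. Let $x=\pi(\omega)$.

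Let $m_\nu\geq l_0$, let $v\in\V$, and let $w$ be the prefix of $\omega$ of length $m_\nu-l_0$. Then $\|g_\nu\varphi v\|_{B_w}\geq R_{l_0}\geq1$. By \eqref{Derivative}, the function $\log\|g_\nu\varphi v\|$ has Lipschitz constant $O(\|g_\nu\|)$ on the root. By \eqref{Level}, the radius of $B_w$ is at most $\rho\theta^{-l_0-1}/\|g_\nu\|$. Hence
\[
\log\|g_\nu\varphi(x)v\|\geq-O(\theta^{-l_0}),
\]
uniformly in $\nu$ and $v$. Only finitely many $\nu$ have $m_\nu<l_0$. By \eqref{Mahler}, the set $\{g_\nu\varphi(x)\Gamma\}$ is bounded. This proves Theorem \ref{Existence}, given Proposition \ref{Key}.

\subsection{Proof of Proposition \ref{Key} in case (A).}

We need the quantitative nondivergence estimate of Kleinbock and Margulis \cite{KM98}. On $\Sigma$ their proof is short, and we include it.

A subgroup $\Delta\subset\Z^d$ is \emph{primitive} if $\Delta=\R\Delta\cap\Z^d$. For a linear map $h$ from $\R^d$ to a Euclidean space, put $\cov(h\Delta)=\|h\xi_1\wedge\dots\wedge h\xi_j\|$, where $\xi_1,\dots,\xi_j$ is a basis of $\Delta$. For $\Delta=0$ this is $1$.

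\begin{lemma}\label{Nondivergence}
Fix $d'\geq d$ and a finite-dimensional space $\mathcal E$ of functions analytic near the root. There is $\alpha>0$ with the following property. Let $h$ be a $d'\times d$ matrix with entries in $\mathcal E$, and let $u$ be a word such that $\max_{[u]}\cov(h\Delta)\geq1$ for all primitive $\Delta$. Then, for $0<\e\leq1$,
\[
\mu\{\omega\in[u]:\|h(\omega)\xi\|<\e\text{ for some }\xi\in\Z^d\setminus\{0\}\}\ll\e^\alpha\mu[u],
\]
with an implied constant independent of $h$.
\end{lemma}

\begin{proof}
Write $f_\Delta=\cov(h\Delta)$. This is the norm of a map whose coordinates lie in the span of the products of at most $d$ elements of $\mathcal E$. By Lemma \ref{Analytic}(2) there are $C',\alpha>0$ such that
\begin{equation}\label{GoodCov}
\max_{[z]}f_\Delta\geq1\quad\Longrightarrow\quad\mu\{\omega\in[z]:f_\Delta(\omega)<\e\}\leq C'\e^\alpha\mu[z].
\end{equation}

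Let $\mathcal P$ be a set of nonzero primitive subgroups, ordered by inclusion. Call $\omega$ \emph{protected} for $\mathcal P$ if there is a chain $\mathcal C\subset\mathcal P$, possibly empty, such that
\begin{itemize}
\item $\e\leq f_\Delta(\omega)<1$ for all $\Delta\in\mathcal C$, and
\item $f_\Delta(\omega)\geq1$ for all $\Delta\in\mathcal P\setminus\mathcal C$ which are comparable with every member of $\mathcal C$.
\end{itemize}
Suppose that chains in $\mathcal P$ have at most $s$ members, and that $\max_{[u]}f_\Delta\geq1$ for all $\Delta\in\mathcal P$. We show by induction on $s$, for all words $u$, that the unprotected points of $[u]$ lie in a set of measure at most $C_s\e^\alpha\mu[u]$. Here $C_0=0$ and $C_s=k(C_{s-1}+C')$.

The case $s=0$ is trivial. A point where $f_\Delta\geq1$ for all $\Delta\in\mathcal P$ is protected by the empty chain. Every other point of $[u]$ lies in a maximal cylinder $[z]$ on which some $f_\Delta$, $\Delta\in\mathcal P$, is everywhere less than $1$. These cylinders are disjoint and properly contained in $[u]$. Fix one, together with its $\Delta$. Let $z'$ be $z$ without its last letter, and let $\mathcal P'$ consist of the members of $\mathcal P\setminus\{\Delta\}$ comparable with $\Delta$. By maximality, the induction hypothesis applies to $\mathcal P'$ on $[z']$, and \eqref{GoodCov} applies to $\Delta$ on $[z']$. So, outside a set of measure $(C_{s-1}+C')\e^\alpha k\mu[z]$, each point of $[z]$ satisfies $f_\Delta\geq\e$ and is protected for $\mathcal P'$ by some chain $\mathcal C$. It is then protected for $\mathcal P$ by $\mathcal C\cup\{\Delta\}$. Summing over $z$ completes the induction.

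Now let $\mathcal P$ consist of all nonzero primitive subgroups, so that $s=d$. Let $\omega$ be protected by $\mathcal C$, and let $0\neq\xi\in\Z^d$. Let $\Delta$ be the largest member of $\mathcal C\cup\{0\}$ not containing $\xi$, and let $\Delta'$ be the primitive subgroup spanned by $\Delta$ and $\xi$. Then $\Delta'$ is comparable with every member of $\mathcal C$. Hence
\[
\e\leq f_{\Delta'}(\omega)\leq f_\Delta(\omega)\,\|h(\omega)\xi\|\leq\|h(\omega)\xi\| .\qedhere
\]
\end{proof}

We turn to the proposition. By enlarging $C$, we may assume that $R$ exceeds any given constant. Put $\Phi=g\varphi$ and $Y_i=gZ_i$. Let $\mathcal B\subset[u]$ be the union of the cylinders of the words to be counted. We have to show that
\begin{equation}\label{Goal}
\mu(\mathcal B)\ll R^{-\alpha}\mu[u].
\end{equation}
By Lemma \ref{Analytic}(1) and \eqref{Derivative}, for each $\omega\in\mathcal B$ there is $v\in\V$ such that, at $\omega$,
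\begin{equation}\label{AlmostFixed}
\|\Phi v\|<R\qquad\text{and}\qquad\theta^m\|Y_i\cdot\Phi v\|\ll R\quad(1\leq i\leq p).
\end{equation}
This paragraph applies in case (R) as well.

Let $\Phi^*$ be the inverse transpose of $\Phi$, so that $\Phi^*\Z^d$ is the lattice dual to $\Phi\Z^d$. Define a $(d+p)\times d$ matrix function $h$ by
\[
h\xi:=\bigl(\Phi^*\xi,\ \theta^m\langle\Phi^*\xi,Y_1\rangle,\ \dots,\ \theta^m\langle\Phi^*\xi,Y_p\rangle\bigr).
\]
Since $\langle\Phi^*\xi,Y_i\rangle=\langle\xi,\varphi^{-1}Z_i\rangle$, the entries of $\Phi^*$ and of $h$ lie in a finite-dimensional space $\mathcal E$ which does not depend on $g$ or $m$.

\begin{lemma}\label{ShortVector}
At each $\omega\in\mathcal B$ there is a nonzero $\xi\in\Z^d$ with $\|\Phi^*\xi\|<R^{-1}$ or $\|h\xi\|\ll R^d$.
\end{lemma}

\begin{proof}
All functions are evaluated at $\omega$. Assume that the unimodular lattice $\Phi^*\Z^d$ has no nonzero vector shorter than $R^{-1}$. By Minkowski's second theorem there are linearly independent $\xi_1,\dots,\xi_d\in\Z^d$ with $\prod\|\Phi^*\xi_i\|\ll1$. Let $v\in\bigwedge^j\Z^d$ be as in \eqref{AlmostFixed}. Every exterior product $\eta$ of $j$ of the $\xi_i$ satisfies
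\[
\|\Phi^*\eta\|\ll R^{d-j}\leq R^{d-1}.
\]
These products span $\bigwedge^j\R^d$. By \eqref{NotFixed} we can choose $\eta$ among them such that the linear form $X\mapsto\langle\eta,X\cdot v\rangle$ on $\g$ is not zero. This form is integral on $\g_\Z$, because $\g_\Z$ is closed under the bracket. So it equals $\langle\xi,\cdot\rangle$ for some nonzero $\xi\in\Z^d$.

As $\Phi$ is an automorphism of $\g$, we have for every $Y\in\g$
\[
\langle\Phi^*\xi,Y\rangle=\langle\eta,(\Phi^{-1}Y)\cdot v\rangle=\langle\Phi^*\eta,Y\cdot\Phi v\rangle .
\]
Letting $Y$ run through the unit vectors, the first part of \eqref{AlmostFixed} gives $\|\Phi^*\xi\|\ll R^d$. Taking $Y=\theta^mY_i$, the second part gives the same bound for the remaining coordinates of $h\xi$.
\end{proof}

\begin{lemma}\label{Covolumes}
For large $R$, both $\Phi^*$ and $R^{-(d+1)}h$ satisfy the hypothesis of Lemma \ref{Nondivergence} on $[u]$.
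\end{lemma}

\begin{proof}
Let $\Delta$ be primitive of rank $j$, with $0<j<d$. Let $v\in\V$ be the exterior product of a basis of $\Delta^\perp\cap\Z^d$. Since $\det\Phi=1$, duality gives $\cov(\Phi^*\Delta)=\|\Phi v\|$. Orthogonal projection does not increase covolumes. So Lemma \ref{Analytic}(3) and \eqref{KeyHyp} yield
\[
\max_{[u]}\cov(h\Delta)\geq\max_{[u]}\cov(\Phi^*\Delta)\gg\hgt_g(u)\geq R^D .
\]
For $\Delta=\Z^d$ we have $\cov(\Phi^*\Z^d)=1$. By (E1) and \eqref{KeyHyp},
\[
\cov(h\Z^d)=\det\Bigl(I+\theta^{2m}\sum_iY_iY_i^{T}\Bigr)^{1/2}\geq\theta^m\max_i\|Y_i\|\gg R^D .
\]
Multiplying $h$ by $R^{-(d+1)}$ divides covolumes by at most $R^{d(d+1)}=R^{D-1}$.
\end{proof}

By Lemma \ref{ShortVector}, at each point of $\mathcal B$ one of the two matrices of Lemma \ref{Covolumes} sends a nonzero integer vector to a vector of length $O(R^{-1})$. Lemma \ref{Nondivergence} now gives \eqref{Goal}.

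\begin{remark}
Recording derivatives in additional coordinates of a lattice is a device of Bernik, Kleinbock and Margulis \cite{BKM}. The passage from an almost fixed integral vector to its stabilizer was suggested by the avoidance principle for unipotent flows of Lindenstrauss, Margulis, Mohammadi and Shah \cite{LMMS}.
\end{remark}

\subsection{Proof of Proposition \ref{Key} in case (R).}

Again $R$ is large, and we prove \eqref{Goal}. Here the short vector is produced by an additional diagonal element, as in \cite{BNY}. Multiplying $g$ on the left by an element of $K$ changes none of the norms involved. So we may assume that $g\in a_tK$ with $t\geq0$. Then $\|g\|=e^{qt}$, and $e^{-t}\leq\|g\|^{-1/2}\leq R^{-D/2}$ by \eqref{KeyHyp}. Let $b=a_{-2\log R}$, which acts on $\g_j$ by $R^{-2j}$.

\begin{lemma}\label{ShortRankOne}
At each $\omega\in\mathcal B$ there is $v\in\V$ with $\|b\Phi v\|\ll R^{-1}$.
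\end{lemma}

\begin{proof}
Let $v$ be as in \eqref{AlmostFixed}. Write $y=\Phi v=y_-+y_0+y_+$, according to negative, zero and positive degree. By (E1) we can choose $i$ such that $Y=Y_i/\|g\|$ has norm $\asymp1$. Its component $Y'$ in $\g_q$ satisfies $\|Y-Y'\|\ll e^{-t}\leq R^{-D/2}$. In particular $\|Y'\|\asymp1$. From \eqref{AlmostFixed} and \eqref{KeyHyp} we get $\|[Y,y]\|\ll R^{1-D}$, and hence $\|[Y',y]\|\ll R^{1-D/2}$.

Every nonzero element of $\g_q$ is the raising element of an $\mathfrak{sl}_2$-triple whose neutral element acts on $\g_j$ by $2j/q$. Therefore $\ad Y':\g_j\to\g_{j+q}$ is injective for $j<0$, with a uniform lower bound by compactness. It follows that
\[
\|y_-\|\ll R^{1-D/2}.
\]
Since $y\in G\g_q$, we have $(\ad y)^d=0$. Expanding $(\ad y-\ad y_-)^d$ gives
\[
\|(\ad(y_0+y_+))^d\|\ll R^{d-1}\|y_-\|\ll R^{d-D/2}.
\]
The degree-preserving part of this operator is $(\ad y_0)^d$. The operator $\ad y_0$ is normal, being the sum of a skew-symmetric operator which preserves degrees and a multiple of the grading operator. So $\|y_0\|\ll R^{1-D/(2d)}$. As $d\geq3$, we have $D\geq4d\geq12$, and thus
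\[
\|by\|\leq R^4\|y_-\|+\|y_0\|+R^{-2}\|y_+\|\ll R^{-1}.\qedhere
\]
\end{proof}

Put $f_v=\|b\Phi v\|$. By Lemma \ref{Analytic}(3) and \eqref{KeyHyp} we have $\max_{[u]}f_v\gg R^{D-4}$, so this maximum is at least $1$. The open set $\{\omega\in[u]:f_v(\omega)<1\}$ is therefore a disjoint union of maximal cylinders $[z]$ properly contained in $[u]$. Let $z'$ be $z$ without its last letter. Then $\max_{[z']}f_v\geq1$. By Lemma \ref{Analytic}(2) on $[z']$, the points of $[z]$ where $f_v$ obeys the bound of Lemma \ref{ShortRankOne} have measure $\ll R^{-\alpha}\mu[z]$.

By \eqref{Disjoint}, cylinders belonging to different $v$ are disjoint. Summing over all $v$ and $z$ gives \eqref{Goal}. This completes the proof of Proposition \ref{Key}, and with it the proofs of all the theorems.

\end{document}
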